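# Breaking the Sorting Barrier for Minimum-Cost Arborescences

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic algorithm that finds a minimum-cost arborescence (directed minimum spanning tree) of a digraph with real arc costs in $O(m\sqrt{\log n}\,(\log\log n)^{1/4})$ time. Costs are only added and compared. On sparse graphs this improves the $O(m+n\log n)$ bound of Gabow, Galil, Spencer and Tarjan from 1986. The algorithm contracts whole shortest-path balls. It finds each ball by a search, built by guarded bootstrapping, whose cost depends only on the number of arcs that the contraction destroys.

## 1. Introduction

Let $G$ be a digraph with $n$ vertices, $m$ arcs with real costs, and a root $r$ that reaches every vertex. An *arborescence* is a spanning tree directed away from $r$. We want one of minimum cost.

### Previous results

Chu and Liu [7], Edmonds [11] and Bock [2] solved the problem by contracting cycles. Tarjan [21] implemented their method in $O(\min\{m\log n,n^2\})$ time; see also [5]. Gabow, Galil, Spencer and Tarjan [15] obtained $O(m+n\log n)$. For integer costs that fit in a machine word, Mendelson, Tarjan, Thorup and Zwick [18] obtained $O(m\log\log n)$ deterministic time, using the bits of the costs.

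For real costs, the bound of [15] has to our knowledge not been improved, and it is still the bound quoted in 2026 [8]. Gabow et al. showed that sorting reduces to finding the order in which Edmonds' algorithm performs its contractions. Their bound has been described as likely optimal [3].

The analogous barrier for directed shortest paths was broken by Duan, Mao, Mao, Shu and Yin [9]. On sparse graphs, their bound was improved to:

- $O(n\sqrt{\log n\log\log n})$ by Duan, Mao, Shu and Yin [10];
- $O(n\sqrt{\log n}(\log\log n)^{1/4+o(1)})$ by Cai [4];
- $O(n\sqrt{\log n}(\log\log n)^{1/4})$ by Grishin and Zabokritskiy [16].

These results do not transfer directly. The known reduction from arborescences to shortest paths, due to Lovász [17] and Fischer and Oshman [13], uses logarithmically many rounds of shortest-path computations. It gives only $O(m\log n)$ even if each round takes linear time.

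### New results

Logarithms are binary. Put $\varphi(x)=\sqrt{\log x}\,(\log\log x)^{1/4}$ for $x\ge4$, and $\varphi(x)=\varphi(4)$ for smaller $x$.

**Theorem 1.** A minimum-cost arborescence of a digraph with arbitrary real costs can be found deterministically in $O(m\,\varphi(n))$ time in the comparison–addition model.

This improves on [15] whenever $m=o(n\sqrt{\log n}/(\log\log n)^{1/4})$. It also gives maximum-weight branchings in $O((m+n)\varphi(n))$ time: negate the weights and add a root with a zero-cost arc to every vertex.

The $s$–$t$ shortest-path problem with nonnegative lengths is a special case [13]: take root $s$ and add zero-cost arcs from $t$ to every vertex. So on sparse graphs Theorem 1 matches the best bound we know for that special case.

The main tool is the following local search.

**Theorem 2.** Let $H$ be a digraph with nonnegative real lengths, out-degree at most 3 and arbitrary in-degree, accessed by adjacency queries. The $q$ vertices nearest to a given source can be found deterministically in $O(q\,\varphi(q))$ time, with their distances and shortest-path parents. The output is not sorted.

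### Ideas and credit

The starting point is Cai's *guarded bootstrapping* [4]. He replaces the small Dijkstra searches inside the recursion of [10] by fresh calls to a faster solver. These calls run under frozen ceilings, and a call that is stopped early is charged only for what it explored. A similar device appears in [16], where it is credited to an earlier public draft.

Arborescences need such a stoppable search, with a stronger guarantee. The bound in [4] counts the vertices discovered, which need not be the nearest ones. We can pay only for those that precede the stopping point in distance order. Section 4 proves a bootstrapping lemma in this form. Its recursion and tree grouping follow [10], and the innermost solver in Section 5 uses the presorted walks of [16].

Section 3 reduces Theorem 1 to Theorem 2. It contracts balls as in [17, 13] and views heaps as parts of a graph as in Eppstein [12]. It schedules and melds heaps as Cheriton and Tarjan [6] do for undirected spanning trees. The new point is that all the searches together have total output size $O(m)$.

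The only results used without proof are (T1)–(T4) below.

## 2. Preliminaries

**Model.** We use a RAM with $O(\log(m+n))$-bit words for discrete data. Reals can be copied, added and compared in unit time. Subtraction is simulated with constant overhead by storing $x-y$ as the pair $(x,y)$.

A search may use a constant number of arrays indexed by vertices. These are initialized once, outside the bound of Theorem 2, and each search clears the entries it touched.

**Standard tools.**

- **(T1)** Selection by rank takes linear time [1].
- **(T2)** Leftist heaps are heap-ordered binary trees, and their subtrees are leftist heaps. Any $p$ of them, with $N$ nodes in total, can be melded into one in $O(p\log(2+N/p))$ time [6; 22, §3.3]. We store each non-root key as its difference from the parent's key. This preserves the bound and lets us add a constant to all keys of a heap in $O(1)$ time.
- **(T3)** The $M$ smallest keys of a heap-ordered binary tree can be found in $O(M)$ time [14].
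- **(T4)** Union–find on $n$ elements performs all unions and $F$ finds in $O(F+n\log\log n)$ time. This is a weak form of the bound in [20].

**Labels.** Let $H$ be a finite digraph with out-degree at most 3, lengths $w\ge0$, and numbered arcs. A *label* is a triple $z=(\lambda,h,e)$ of a length, a hop count and a last arc. It *sits at* the head of $e$, written $v(z)$. Labels are ordered lexicographically.

For an arc $e'$ leaving $v(z)$, define the extension
$$z\oplus e'=(\lambda+w(e'),\,h+1,\,e').$$
Extension strictly increases a label. If $z'\le z$ sit at the same vertex, then $z'\oplus e'\le z\oplus e'$.

**Guarded instances.** A *guard* declares some labels *allowed*. If $z$ is allowed, every smaller label at the same vertex must be allowed too. An *instance* consists of $H$, a guard, and an allowed start label $z_0$ at a vertex $s$. The arc of $z_0$ may be a dummy arc into $s$.

A label is *attainable* if it arises from $z_0$ by extensions that all produce allowed labels. A vertex $v$ is *reachable* if some attainable label sits there, and $\pi(v)$ is the least such label. The minimum exists because removing a closed subwalk does not increase any later label. Distinct vertices have distinct values of $\pi$.

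We have $\pi(s)=z_0$. Suppose $v\ne s$ and the last arc of $\pi(v)$ is $e=(u,v)$. Then $\pi(u)\oplus e\le\pi(v)$, so this extension is allowed, and hence it equals $\pi(v)$. We call $u$ the *parent* of $v$. Parents form a tree rooted at $s$, along which $\pi$ increases.

The query $\mathrm{Nearest}(q)$ asks for the $q$ reachable vertices with the smallest values of $\pi$, together with these values. If fewer than $q$ vertices are reachable, it asks for all of them. A *step* is a RAM operation, an adjacency query or an evaluation of the guard.

The precise form of Theorem 2 is that **$\mathrm{Nearest}(q)$ can be answered in $O(q\varphi(q))$ steps**.

## 3. From nearest vertices to arborescences

**Proposition 3.** Suppose $\mathrm{Nearest}(q)$ takes $O(qf(q))$ steps, where $f\ge1$ is nondecreasing. Then a minimum-cost arborescence can be found in $O(mf(2m)+m\log\log n)$ time.

This and Theorem 2 imply Theorem 1. Indeed, in linear time we can delete loops and keep only the cheapest of any parallel arcs, after which $m\le n^2$.

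Reverse all arcs. From now on, an arborescence chooses one outgoing arc at each vertex other than $r$, so that every vertex reaches $r$. Delete the arcs leaving $r$. Subtract the least cost from all costs, so that costs are nonnegative. This shifts the cost of every arborescence equally.

### 3.1 State

The algorithm maintains three things.

- A partition of the vertices into *blocks*, one of which is $\{r\}$. Let $G'$ be the graph with each block contracted. Heads and tails below refer to blocks.
- For each block, a leftist heap of arcs with that tail, keyed by a current cost $c\ge0$. It contains all non-loop arcs leaving the block, and possibly some loops. Only the heap of $\{r\}$ is empty.
- For some blocks, a *pointer*: an outgoing non-loop arc of current cost zero. Pointers form a forest. In each tree they lead to its *sink*, the only block of the tree without a pointer.

Initially the blocks are singletons and there are no pointers. Two union–find structures give the block and the tree of a vertex.

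Each *phase* selects a tree $\mathcal T$ not containing $r$ and attaches it to another tree. After $n-1$ phases, the pointers form an arborescence of $G'$ of cost zero, which is optimal.

### 3.2 One phase

Let $X$ be the sink of $\mathcal T$. Let $\delta(Y)$ be the distance from $X$ to $Y$ in $G'$ under the current costs.

Define an implicit graph $H$ whose vertices are the heap nodes, that is, the surviving arcs of $G$. A node $e$ has:

- an arc of length $c(e')-c(e)$ to each of its heap children $e'$;
- unless its head is $\{r\}$, an arc of length $c(e')$ to the root $e'$ of its head's heap.

Lengths are nonnegative, out-degrees are at most 3, and an adjacency query uses $O(1)$ finds. Start at the root $e_0$ of the heap of $X$, with initial length $c(e_0)$, and allow all labels.

Lengths telescope inside each heap. So walks in $H$ from $e_0$ to $e$ correspond to walks in $G'$ that start at $X$ and end with the arc $e$, with the same total length. The length component of $\pi(e)$ is therefore
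$$\lambda(e)=\delta(\operatorname{tail}e)+c(e).\tag{1}$$

Call a node an *exit* if its head is outside $\mathcal T$. Some exit is reachable, since $X$ reaches $r$. Run $\mathrm{Nearest}(q)$ for $q=1,2,4,\dots$ until the answer contains an exit. Let $e^*$ be the exit with the least label, and put
$$\Delta=\lambda(e^*),\qquad K=\{e:\pi(e)<\pi(e^*)\}.$$
This takes $O((|K|+1)f(2m))$ steps.

**The ball.** Let $C_0$ consist of $X$ and the heads of the nodes in $K$. No node of $K$ is an exit, so $C_0\subseteq\mathcal T$.

The tail of a reachable node is either $X$ or the head of a node with a smaller label. Hence the tails of all nodes in $K\cup\{e^*\}$ lie in $C_0$.

For $Y\ne X$, (1) shows that $\delta(Y)$ is the minimum of $\lambda(e)$ over the nodes with head $Y$. So $C_0$ contains every block with $\delta<\Delta$, and only blocks with $\delta\le\Delta$.

For $Y\in C_0\setminus\{X\}$, let $\operatorname{in}(Y)\in K$ be the node with head $Y$ and least label. Then $\lambda(\operatorname{in}(Y))=\delta(Y)$. Its tail is $X$, or a block $Y'$ for which $\operatorname{in}(Y')$ has a smaller label. So these arcs form a shortest-path tree from $X$ on $C_0$.

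Now close $C_0$ under pointers. Starting with $C=C_0$, whenever a block of $C$ points to a block $Y\notin C$, add $Y$ and let $\operatorname{in}(Y)$ be that pointer. The pointer costs zero and $\delta(Y)\ge\Delta$, so both of its ends have distance exactly $\Delta$.

In $O(|K|+|C|)$ steps we have obtained a set $C\subseteq\mathcal T$, and the distances of its blocks, such that:

- **(C1)** $\delta\le\Delta$ on $C$, and $\delta\ge\Delta$ outside $C$.
- **(C2)** $X\in C$, and the pointers of blocks in $C$ stay in $C$.
- **(C3)** The arcs $\operatorname{in}(\cdot)$ form a shortest-path tree from $X$ on $C$.

**Contraction.** Record $C$, its pointers and its shortest-path tree. Merge $C$ into one block.

Every node of $K$ is now a loop, and we delete it. A non-root heap node can be entered in $H$ only from its heap parent, so $K$ is closed under heap parents. The deletion therefore leaves at most $|C|+|K|$ whole subtrees of the heaps of $C$.

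Add $\delta(Y)-\Delta$ to the keys of each subtree that came from block $Y$, and meld all the subtrees. By (1), a surviving node $e$ gets the cost $\lambda(e)-\Delta$. This is nonnegative because $e\notin K$.

The arc $e^*$ gets cost zero and becomes the pointer of the new block. Pointers outside $C$ keep cost zero. Thus $\mathcal T$ is attached to another tree, and the state of §3.1 is restored.

### 3.3 Correctness

Let $G''$ be the graph after the phase, with costs $c''$.

**Lemma 4.** $\mathrm{OPT}(G')=\Delta+\mathrm{OPT}(G'')$. Moreover, every arborescence $A''$ of $G''$ expands to an arborescence of $G'$ of cost $c''(A'')+\Delta$.

*Proof.* Let $e$ be the arc of $A''$ leaving the new block, and let $Y\in C$ be its tail in $G'$. Give $Y$ the arc $e$. Give the other blocks on the tree path from $X$ to $Y$ their arcs on that path. Give all remaining blocks of $C$ their old pointers.

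By (C2), following pointers stays in $C$ and eventually meets the path. So every block of $C$ reaches $Y$ inside $C$, and the result is an arborescence. The arcs chosen at $C$ cost $\delta(Y)+c(e)=c''(e)+\Delta$. This proves the second claim.

Conversely, let $A$ be an arborescence of $G'$, and let $P$ be its path from $X$ to $\{r\}$. Let $e$ be the last arc of $P$ with tail in $C$, and call that tail $Y$. After $e$, the path avoids $C$. Therefore $e$ and the arcs of $A$ with tails outside $C$ form an arborescence $A''$ of $G''$.

The discarded arcs of $A$ cost at least $\delta(Y)$. If $P$ stays in $C$ until $Y$, then that prefix is discarded and costs at least $\delta(Y)$. Otherwise, the prefix ending at the first block outside $C$ is discarded, and by (C1) it costs at least $\Delta\ge\delta(Y)$.

Since $\delta(Y)+c(e)=c''(e)+\Delta$, we get $c(A)\ge c''(A'')+\Delta$. ∎

Undoing the phases in reverse order thus gives an optimal arborescence of $G$.

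Each expansion needs the member of $C$ that contains the original tail of $e$. As in [5], we use the forest of nested blocks, which has fewer than $2n$ nodes. When a block receives an arc that it did not inherit from its enclosing block, walk from the arc's original tail up to that block, recording the child used at each node. The nodes visited are exactly those that will hold this arc. Each node holds at most one arc, so the whole expansion takes $O(n)$ time.

### 3.4 Running time

The *rank* of a tree is $\lfloor\log\nu\rfloor$, where $\nu$ is its number of original vertices. Always select a tree of least rank among those not containing $r$. This least rank never decreases, so buckets implement the choice in $O(n)$ total time.

A selected tree joins either the tree of $r$ or a tree of at least its own rank. In the second case its rank increases. So each vertex lies in a selected tree at most $1+\log n$ times. If $m_i$ counts the input arcs with tails in the $i$th selected tree, then
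$$\sum_i m_i\le m(1+\log n).$$

Each arc is deleted at most once, and each block is merged at most once. Hence $\sum_i|K_i|\le m$ and $\sum_i|C_i|\le2n$. All searches and ball constructions take $O(mf(2m))$ steps. By (T4), their finds increase this by a constant factor and an additive $O(n\log\log n)$.

It remains to bound the melds. Building the initial heaps takes $O(m)$ time by (T2). Phase $i$ melds $p_i\le|C_i|+|K_i|$ heaps of total size at most $m_i$. Put $L=\log n$. From $2+x\le(2+L)(1+x/L)$ we get $\log(2+x)\le\log(2+L)+2x/L$. Therefore
$$\sum_i p_i\log\Bigl(2+\frac{m_i}{p_i}\Bigr)\le\log(2+L)\sum_ip_i+\frac2L\sum_im_i=O(m\log\log n).$$
By (T2), this proves Proposition 3. ∎

## 4. Bootstrapping the nearest-vertex search

**Proposition 5.** Let $k\ge2$ be a power of two and $g\ge1$ an integer. Suppose an *inner solver* answers $\mathrm{Nearest}(j)$ in at most $gj$ steps, for all $j\le k$ and all guarded instances on $H$. Then, for every $q$ and every guarded instance on $H$, $\mathrm{Nearest}(q)$ can be answered in
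$$O\!\left(q\Bigl(kg+\frac{\log q}{k}\Bigr)\right)$$
steps. The implied constant is absolute.

Put $t=kg$ and $b=2^t$, so that $b\ge2k\ge k+2$. We may round $q$ up to a power of two and trim the answer by (T1). If $q<b^3$, Dijkstra's algorithm (the base call below) takes $O(qt)$ steps. So assume $q\ge b^3$.

### 4.1 Two subroutines

**Splitting a forest** (as in [10]). A forest in which every component has at least $k$ vertices can be split in linear time into edge-disjoint subtrees that cover it. Each subtree has at least $k/2$ edges and fewer than $2k$ vertices.

To see this, process each component bottom-up. At a vertex, collect the leftover pieces of its children one at a time, each with its connecting edge. Output the collection, and start a new one, whenever it has at least $k/2$ edges. Leftovers have fewer than $k/2$ edges, so output pieces have fewer than $k$ edges. The component has at least $k/2$ edges, so some piece is output. Join the final leftover to an output piece that it touches.

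**A batch queue** (compare [19]). Consider a queue that holds $O(Mb^3)$ entries with distinct keys. A *pull* removes the $M$ smallest entries, or all entries if there are at most $M$, and reports the least remaining key. We can support insertions in $O(1)$ amortized time and pulls in $O(t)$ amortized time per removed entry.

Keep a leftist heap and a buffer of new entries. If a pull empties the queue, simply list the entries. Otherwise, turn the buffer into a heap in linear time and meld it in, in $O(\log(Mb^3))=O(Mt)$ time. Select the $M$ smallest entries by (T3), and remove them. Meld the at most $M+1$ remaining subtrees in $O(Mt)$ time by (T2).

### 4.2 State and valid calls

Each vertex has a value $d[v]$, which is an attainable label at $v$ or $\infty$. These values only decrease. Initially $d[s]=z_0$, and all other values are $\infty$. A reachable vertex is *complete* if $d[v]=\pi(v)$. Some vertices are marked *settled*; initially none are.

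An *item* is an immutable record of a label. Initially the only item is $z_0$. All other items are created by the following operation.

> $\mathrm{Settle}(Z)$: Mark all of $Z$ settled. For each arc $e=(u,v)$ with $u\in Z$ and $v$ unsettled, let $z=d[u]\oplus e$. If $z$ is allowed and $z\le d[v]$, set $d[v]=z$ and create the item $z$.

Each arc creates at most one item, and different items have different labels. An item $z$ is *live* if $v(z)$ is unsettled and $d[v(z)]=z$. Otherwise it is *dead*, and it stays dead.

We maintain the following invariant.

- **(I)** Settled vertices are complete, and the settled set is closed under parents.

Let $v$ be reachable and unsettled, and let $o$ be the first unsettled vertex on the tree path from $s$ to $v$. By (I), the item $\pi(o)$ has been created and is live. We call it the *lead* of $v$. It is at most $\pi(v)$.

The recursive procedure $\mathrm{Search}(S,B,N)$ receives a set $S$ of items, a bound $B$ and a quota $N$. The call is *valid* if, at entry:

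- **(V1)** $|S|\le N/b$, and all items of $S$ are below $B$.
- **(V2)** Every incomplete vertex $v$ with $\pi(v)<B$ has its lead in $S$.

The *target* of the call is fixed at entry:
$$T=\{v\text{ unsettled}:\ \pi(v)<B\text{ and the lead of }v\text{ is in }S\}.$$
The top call is $\mathrm{Search}(\{z_0\},\infty,q)$. It is valid, and its target consists of all reachable vertices.

### 4.3 The procedure

A call first discards the dead items of $S$. Let $U$ denote the set of vertices settled since the call began, including those settled by its descendants.

Each item is held by one call at a time. A call keeps any item that is not in its heap or queue on a side list. At the end it returns a bound $\beta$, the set $U$, and all live items it holds. Only dead items are ever discarded.

**Base call ($N<b^3$).** Put $S$ in a binary heap. While the heap is nonempty and $|U|<N$, extract the least item $z$. If $z$ is live, run $\mathrm{Settle}(\{v(z)\})$ and insert the new items that are below $B$. At the end, let $\beta$ be the least item in the heap, or $B$ if the heap is empty.

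**Recursive call ($N\ge b^3$).**

1. **Grow.** The values $d$ are frozen during this step. Define an inner guard that allows $z$ exactly when
$$z\text{ is allowed},\qquad z<B,\qquad z\le d[v(z)].$$
Start with an empty forest $\mathcal F$, regarded as undirected. For each $x\in S$ in turn, run the inner solver with this guard and start label $x$. Ask $\mathrm{Nearest}(j)$ for $j=1,2,4,\dots,k$, stopping as soon as one of these cases applies, tested in order.
   - *Contact.* The answer contains a vertex of $\mathcal F$. Let $y$ be the one with the least inner label. Add to $\mathcal F$ the inner parent tree on $y$ and the vertices with smaller inner labels. This tree meets the old forest only in $y$.
   - *Failure.* The answer has fewer than $j$ vertices. Save it, and move $x$ to the side list.
   - *New tree.* We have $j=k$. Add the inner parent tree on the $k$ vertices to $\mathcal F$.

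2. **Publish.** For each vertex $v$ in a saved answer, with inner label $z$, set $d[v]\leftarrow\min\{d[v],z\}$. Let $W$ be the set of these vertices.

3. **Group.** Every component of $\mathcal F$ has at least $k$ vertices. Split $\mathcal F$ as in §4.1. Assign each non-failed item $x$ to one subtree containing $v(x)$. The items assigned to one subtree form a *group*. Insert the nonempty groups into a batch queue with $M=N/b^3$, each keyed by its least item.

4. **Recurse.** Set $\beta=-\infty$. While the queue is nonempty and $|U|<N$:
   - Pull. Let $B'$ be the least remaining key, or $B$ if there is none.
   - Move all items below $B'$ from the pulled entries into a set $S'$. Reinsert each entry that is still nonempty, with its new key.
   - Call $\mathrm{Search}(S',B',N/b)$. If it returns the bound $\beta'$, set $\beta\leftarrow\max\{\beta,\beta'\}$.
   - Insert each returned item that is below $B$ as a *singleton* entry.

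5. **Finish.** If the queue is empty, set $\beta=B$. Run $\mathrm{Settle}(Z)$ with $Z=\{v\in W\text{ unsettled}:d[v]<\beta\}$.

A call is *full* if its heap or queue ends empty, and *partial* otherwise.

### 4.4 Correctness

**Lemma 6.** Suppose (I) holds at the entry of a valid call.

(a) Every item of $S$ that is live at entry sits in $T$.

(b) Let $z$ be an attainable label at $u\in T$, and let $e=(u,v)$. Suppose $z\oplus e$ is allowed, is below $B$, and is at most $d[v]$ at some time during the call. Then $v\in T$.

*Proof.* Let $y$ be the item in (a), or the extension in (b), and let $v=v(y)$. Then $\pi(v)\le y<B$. If $\pi(v)<y$, then $v$ was incomplete at entry, and (V2) gives $v\in T$.

Suppose $y=\pi(v)$. In (a), either $y=z_0$ or $y$ was created by settling the parent of $v$. So $y$ is the lead of $v$. In (b), $u$ is the parent of $v$. So at entry $v$ was unsettled and had the same lead as $u$. ∎

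By induction along walks, Lemma 6 shows that **every vertex reachable in an inner instance of step 1 lies in $T$**. In particular, $W$ and the vertices of $\mathcal F$ lie in $T$.

**Lemma 7.** A valid call preserves (I), makes only valid recursive calls, and terminates with
$$\beta\le B,\qquad U=\{v\in T:\pi(v)<\beta\},\qquad |U|\le2N.$$

*Proof.* We use induction on $N$.

*Base call.* By Lemma 6, every item placed in the heap sits in $T$. The lead of every unsettled vertex of $T$ is in the heap. This is true initially, and each new lead is below $B$ and is inserted when created.

Let $z$ be an extracted live item. The lead of $v(z)$ was in the heap and is at most $z$, so it equals $z$. Hence settling $v(z)$ preserves (I).

Extracted labels increase, so at the end all vertices of $U$ have labels below $\beta$. Each unsettled vertex of $T$ has a label at least its lead, which is at least $\beta$. Finally, $|U|\le N$.

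*Recursive call.* Let $T_0$ consist of the vertices of $T$ whose lead at entry fails in step 1. Let $T_1=T\setminus T_0$.

Suppose $v\in T_0$ has lead $x$. The labels $\pi(\cdot)$ along the tree path from $v(x)$ to $v$ all pass the inner guard. Every inner attainable label is attainable in the outer instance, so the inner label of $v$ is $\pi(v)$. A failed answer contains all vertices reachable in its instance. Thus, after step 2, every vertex of $T_0$ is complete and lies in $W$.

We claim that, between iterations of step 4:

(i) $U=\{v\in T_1:\pi(v)<\beta\}$;

(ii) the lead of every unsettled vertex of $T_1$ is in the queue.

Both statements hold initially, since leads are live. Consider one iteration. The set $S'$ consists of all items of the queue below $B'$.

*The child is valid.* Items that are live at the same time sit at distinct vertices, so a group has at most $2k\le b$ items. Hence $|S'|\le bM=(N/b)/b$, which gives (V1).

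An incomplete vertex with label below $B'$ was incomplete at entry, so it lies in $T$. It is not in $T_0$, so it is in $T_1$. By (ii), its lead is in $S'$. This gives (V2).

*The child's target is $\{v\in T_1\text{ unsettled}:\pi(v)<B'\}$.* By (ii), the target contains this set. Conversely, let $v$ be in the child's target, with lead $z$. If $z\in S$, then $z$ did not fail and was already the lead of $v$ at entry, so $v\in T_1$. Otherwise, $z$ was created by settling an ancestor of $v$ that belongs to $U\subseteq T_1$. At entry, $v$ had the same lead as this ancestor, so again $v\in T_1$.

The induction hypothesis now gives (i) for the updated $\beta$. For (ii), consider the current lead of an unsettled vertex of $T_1$. It either stayed in the queue, or was passed to the child, or was created during the child. In the last two cases it is live and below $B$, so it is returned and inserted.

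The loop terminates. A partial child settles a vertex. A full child settles its whole target, so by Lemma 6(a) it returns none of the items of the nonempty set $S'$.

If the queue ends empty, then (ii) shows that all of $T_1$ is settled. So (i) remains true when step 5 sets $\beta=B$. By (i), an unsettled $v\in T_1$ has $d[v]\ge\pi(v)\ge\beta$. Since $T_0\subseteq W\subseteq T$, step 5 has
$$Z=\{v\in T_0:\pi(v)<\beta\}.$$
These vertices are complete, and their unsettled ancestors also lie in $Z$. So (I) is preserved, and $U$ is as claimed.

Finally, fewer than $N$ vertices are settled before the last child. That child settles at most $2N/b$ vertices, and $|W|\le k|S|\le kN/b$. Since $b\ge k+2$, we get $|U|\le2N$. ∎

Consequently,
$$\text{a full call has }U=T,\qquad\text{a partial call has }|U|\ge N\ge b|S|.\tag{2}$$
The top call returns an initial segment of the order given by $\pi$. This segment contains at least $q$ vertices or all reachable vertices. So it answers $\mathrm{Nearest}(q)$ after trimming.

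### 4.5 Cost

At most $2q$ vertices are settled, so there are at most $6q+1$ items. The recursion has $D\le1+(\log q)/t$ depths. Write $S_\gamma$ and $U_\gamma$ for the input and the settled set of a call $\gamma$.

Calls at the same depth settle disjoint sets. With (2), this gives
$$\sum_\gamma|U_\gamma|\le2qD,\qquad \Sigma:=\sum_{\gamma\text{ partial}}|S_\gamma|\le\frac{2qD}{b}.\tag{3}$$

As noted above, **a full call returns none of its input items**. So each item enters at most one full call per depth, and
$$\sum_\gamma(|S_\gamma|+|U_\gamma|)=O(qD).\tag{4}$$
Every input is nonempty, and a call holds at most $|S_\gamma|+3|U_\gamma|\le7N$ items. Thus its queue satisfies the size bound of §4.1. Also, (4) pays for call overhead, settling, filtering and returning items, and inserting singletons.

**Base calls.** They all have the same depth, so together they perform $O(q+\Sigma)$ heap operations. Each operation costs $O(t)$.

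**Failed attempts.** Each costs $O(gk)=O(t)$, including its share of steps 2 and 5. An item that fails in a full call is neither passed down nor returned, so this happens at most once per item. Partial calls contain at most $\Sigma$ failures. The total is $O(t(q+\Sigma))$.

**Successful attempts.** An attempt that stops at size $j$ costs $O(gj)$. It adds at least $\lfloor j/2\rfloor$ new vertices to $\mathcal F$, because its previous answer avoided $\mathcal F$.

In every call, $\mathcal F$ has at most $|U_\gamma|$ vertices. For a full call, this holds because they lie in $T=U_\gamma$. For a partial call, there are at most $k|S_\gamma|\le|U_\gamma|$ of them. By (4), successful attempts and grouping cost $O(gqD)$. A call has at most $2|U_\gamma|/k$ groups.

**Pulled entries.** Each costs $O(t)$, including $O(k)$ to scan and reinsert it. We show that there are $O(q+\Sigma+qD/k)$ of them.

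*Singletons.* Between two pulls of the same item as a singleton, the item must be returned by some call. The first call to return it received it as input, and is therefore partial. So there are at most $6q+1+\Sigma$ singleton pulls.

*Groups of partial calls.* Each pull removes an input item from the group. There are at most $\Sigma$ such pulls.

*Groups of a full call $\gamma$.* Each pull passes the group's least item $x$ to a child. There are three cases.

- The child is partial. This happens at most $\Sigma$ times in total.
- The item $x$ is dead. The child discards it, so this happens at most once per item.
- The child is full and $x$ is live. Then the child settles $v(x)$, by Lemma 6(a). Call such a pull *good*.

Colour each vertex of $U_\gamma$ by the child that settled it, with one extra colour for step 5. The subtree of a group lies in $U_\gamma$. If the group has $p$ good pulls, its subtree contains at least $p$ colours. It therefore contains at least $p-1$ arcs whose ends have different colours.

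For such an arc, $\gamma$ is the deepest call whose settled set contains both ends. The subtrees within one call are edge-disjoint. So each arc is counted at most once in the entire execution. Its tail is settled, so at most $6q$ arcs are counted.

The number of good pulls is thus at most $6q$ plus the number of groups, which is $O(q+qD/k)$.

**Total.** By (3), $t\Sigma=O(qD)$. Also $t/k=g$. The total number of steps is
$$O\bigl(gqD+t(q+\Sigma+qD/k)\bigr)=O(qt+gqD)=O\!\left(q\Bigl(kg+\frac{\log q}{k}\Bigr)\right).$$
This proves Proposition 5. ∎

## 5. Proof of Theorem 2

For bounded $q$, use Dijkstra's algorithm. Otherwise choose powers of two
$$k_0=\Theta\bigl(\sqrt{\log\log q}\bigr),\qquad k_1=\Theta\!\left(\frac{\sqrt{\log q}}{(\log\log q)^{1/4}}\right).$$
We build three solvers. Each has its own arrays, and at most one run of each is active at a time.

**The solver $A_0$, for sizes up to $k_0$.** The first time $A_0$ starts at a vertex $v$, it *prepares* $v$. It builds the trie of all walks from $v$ with at most $k_0$ arcs, ignoring guards. It ranks these walks by length, hop count and last arc, breaking remaining ties arbitrarily. For every start label at $v$, this ranking is consistent with the order of the resulting labels.

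There are at most $3^{k_0+1}=(\log q)^{o(1)}$ such walks, and preparation takes $(\log q)^{o(1)}$ steps. Prepared data are kept until the outermost query ends.

The solver $A_0$ runs Dijkstra's algorithm as in the base call, with quota $j\le k_0$. Each item is the label of a walk with at most $k_0$ arcs, and it keeps a pointer to that walk's trie node. Replace the binary heap by a bit mask of the ranks present, together with an array of items indexed by rank.

For large $q$, the mask has at most $\log q$ bits. A table built once in $O(q)$ time gives its lowest set bit. Insertion and extraction then take constant time. Apart from preparation, $A_0$ answers $\mathrm{Nearest}(j)$ in $O(j)$ steps.

**The solver $A_1$, for sizes up to $k_1$.** Apply Proposition 5 to $A_0$ with $k=k_0$. Apart from preparation, $A_1$ answers $\mathrm{Nearest}(j)$ in at most $g_1j$ steps for $j\le k_1$, where
$$g_1=O\!\left(k_0+\frac{\log k_1}{k_0}\right)=O\bigl(\sqrt{\log\log q}\bigr).$$

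**The solver $A_2$.** Apply Proposition 5 to $A_1$ with $k=k_1$. Apart from preparation, $A_2$ answers $\mathrm{Nearest}(q)$ in
$$O\!\left(q\Bigl(k_1g_1+\frac{\log q}{k_1}\Bigr)\right)=O(q\,\varphi(q))$$
steps.

**The cost of preparation.** Each run of $A_0$ occurs inside a run of $A_1$, made in step 1 of some call $\gamma$ of $A_2$. Its start vertex is reachable in the instance given to $A_1$. By Lemma 6, it lies in the target of $\gamma$.

If $\gamma$ is full, this vertex is one of the $O(q)$ vertices settled by $A_2$.

If $\gamma$ is partial, its step 1 takes $O(t|S_\gamma|)$ steps apart from preparation, so it starts $A_0$ at most that many times. Here $t,b,D,\Sigma$ refer to $A_2$. By (3), the number of these starts is
$$O(t\Sigma)=O\!\left(\frac{q\,(t+\log q)}{2^t}\right)=O(q),$$
because $t\ge k_1\ge\log\log q$ for large $q$.

So $O(q)$ distinct vertices are prepared, at total cost $q(\log q)^{o(1)}=O(q\varphi(q))$. This proves Theorem 2. With Proposition 3, it proves Theorem 1. ∎

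## 6. Remarks

Bit masks are not needed to break the barrier. Apply Proposition 5 once to binary-heap Dijkstra, with $g=O(\log k)$ and $k=\Theta(\sqrt{\log q/\log\log q})$. This already gives arborescences in $O(m\sqrt{\log n\log\log n})$ time.

Theorem 1 does not improve on $O(m+n\log n)$ outside the density range stated in the introduction. By Proposition 3, any faster algorithm for $\mathrm{Nearest}(q)$ would improve it further, down to $O(m\log\log n)$.
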